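\documentclass[11pt]{article}
\usepackage[includeheadfoot,margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[mathscr]{euscript}
\usepackage[round]{natbib}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbf E}
\newcommand{\eF}{\mathscr F}
\newcommand{\eP}{\mathscr P}
\newcommand{\eE}{\mathscr E}
\newcommand{\eH}{\mathscr H}
\newcommand{\sD}{\mathsf D}
\newcommand{\su}{\mathsf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\deq}{\coloneqq}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

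\begin{document}
\title{An Exact Variational Formula for Expected Soft Maxima\\ of Gaussian Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an exact formula for the expected soft maximum of an arbitrary centered Gaussian process with a finite index set, at every inverse temperature. Once the law of the sampled index is fixed, the free energy is the minimum, over channels with a Gaussian input, of a distortion in the canonical metric $d$ plus a log-Sobolev deficit. The Gibbs channels are the only minimizers. At zero temperature, the formula identifies Fernique's functional with the least Gaussian perimeter of a partition with prescribed masses, where the interface between cells $s$ and $t$ has surface tension $d(s,t)$. This solves the Gaussian multi-bubble problem in $\R^n$ for all surface tensions that are distances between points of $\R^n$. Equal tensions give the theorem of Milman and Neeman, including uniqueness, by a proof that needs no regularity theory for minimal surfaces. Our inequalities hold on every complete weighted manifold with Bakry--\'Emery curvature at least one. We also show that the Brenier map minimizes the mean nuclear norm of the Jacobian among all maps that push a Gaussian measure to a given law, and we obtain a superadditive form of the Sudakov--Fernique inequality. The Sherrington--Kirkpatrick model of finite size serves as an example.
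\end{abstract}

\tableofcontents

\section{Introduction and statement of main results}

Let $X=(X_t)_{t\in T}$ be a centered Gaussian process on a finite set $T$. The law of its increments is determined by the canonical metric $d(s,t)\deq(\Ex|X_s-X_t|^2)^{1/2}$, so $\Ex\max_tX_t$ is a function of $d$. The majorizing measure theorem of \citet{Tal87} identifies this function up to universal constants. \citet{CR} extended that theory to the \emph{soft maxima}, or quenched free energies,
\[
\eF_\beta(X;\mu)\deq\frac1\beta\,\Ex\log\sum_{t\in T}\mu(t)e^{\beta X_t},
\]
where $\beta>0$ and $\mu$ belongs to the set $\eP(T)$ of probability measures on $T$. Building on the work of \citet{Liu25}, they proved that
\begin{equation}\label{eq:CR}
\sup_{\mu\in\eP(T)}\eF_\beta(X;\mu)\asymp\sup_{\nu\in\eP(T)}\int_0^\infty\Big(\sqrt{R_\nu(\epsilon^2)}\wedge\beta\epsilon\Big)\dif\epsilon .
\end{equation}
Here $R_\nu$ is the rate-distortion function of $\nu$, and $\asymp$ is equality up to universal factors. Related two-sided bounds and proofs are due to \citet{Liu26} and \citet{Zad}.

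In statistical physics one wants the free energy itself. The model answer is the Parisi formula \citep{Gue,Tal06}. It is an equality, and it has the form of a \emph{minimum}, so that every trial order parameter certifies an upper bound. However, it concerns special covariances in the limit of infinite size. In this paper we show that an exact minimum principle holds for every Gaussian process on a finite set. Like \eqref{eq:CR}, it trades distortion against information. Its zero-temperature limit is a sharp isoperimetric inequality.

\paragraph{Free energies and Fernique functionals.} For $\nu\in\eP(T)$, define
\[
F(X;\nu)\deq\sup_{\tau\sim\nu}\Ex X_\tau,\qquad
F_\beta(X;\nu)\deq\sup_{\tau\sim\nu}\Big\{\Ex X_\tau-\frac1\beta I(X;\tau)\Big\}.
\]
The suprema are over all couplings of $X$ with a random index $\tau$ of law $\nu$, and $I$ is the mutual information. The first functional goes back to \citet{Fer}, and the second is its entropic version, studied by \citet{Liu26}. With $D(\cdot\|\cdot)$ the relative entropy, we have
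\begin{equation}\label{eq:reduction}
\Ex\max_{t\in T}X_t=\max_{\nu}F(X;\nu),\qquad
\eF_\beta(X;\mu)=\max_{\nu}\Big\{F_\beta(X;\nu)-\frac1\beta D(\nu\|\mu)\Big\}.
\end{equation}
The first maximum is attained at the law of a uniformly chosen maximizer of $X$. The second identity is the Gibbs variational principle, and its maximum is attained at the averaged Gibbs measure. Call $X$ \emph{stationary} if a group of isometries of $(T,d)$ acts transitively on $T$. In that case symmetry gives, for the uniform measure $\su_T$,
\begin{equation}\label{eq:stationary}
\Ex\max_{t\in T}X_t=F(X;\su_T),\qquad \eF_\beta(X;\su_T)=F_\beta(X;\su_T).
\end{equation}
Our task is therefore to determine $F$ and $F_\beta$. Points of zero mass can be deleted from $T$, so we assume from now on that $\nu$ has full support.

\paragraph{Channels, distortion, and Fisher information.} Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. We will work on $(\R^n,\gamma_n)$ and, more generally, on the following spaces.

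\begin{definition}
A \emph{$CD(1,\infty)$ space} $(M,\pi)$ is a complete connected smooth Riemannian manifold without boundary, with a probability measure $\pi=e^{-U}\mathrm{vol}$ such that $U$ is smooth and $(\mathrm{Ric}+\nabla^2U)(w,w)\ge|w|^2$ for all tangent vectors $w$.
\end{definition}

\noindent Examples include smooth $1$-uniformly log-concave measures on $\R^n$ and the $n$-sphere of radius $\sqrt{n-1}$, $n\ge2$. The class is closed under products.

\begin{definition}
A \emph{channel} on $(M,\pi)$ is a map $m=(m_t)_{t\in T}:M\to\eP(T)$ such that each $\sqrt{m_t}$ lies in the Sobolev space $W^{1,2}(\pi)$. Its \emph{output law} is $\nu=\int m\dif\pi$. Its distortion, mutual information, and Fisher information are
\[
\sD(m)\deq\sum_{s,t}d^2(s,t)\int m_sm_t\dif\pi,\quad
I(m)\deq\int D(m\|\nu)\dif\pi,\quad
J(m)\deq4\sum_t\int|\nabla\sqrt{m_t}|^2\dif\pi .
\]
Its \emph{deficit} is $\delta(m)\deq\frac12J(m)-I(m)$.
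\end{definition}

\noindent If $Y\sim\pi$ and $\tau,\tau'$ are drawn independently from $m(Y)$, then $\sD(m)=\Ex d^2(\tau,\tau')$ and $I(m)=I(Y;\tau)$. The deficit does not involve $X$ or $\beta$. It is nonnegative by the logarithmic Sobolev inequality \citep{Gro,BGL}, applied to each $m_t$.

\paragraph{Main results: positive temperature.} We say that vectors $(v_t)_{t\in T}$ in $\R^n$ \emph{realize} $d$ if $|v_s-v_t|=d(s,t)$ for all $s,t$. Such vectors always exist when $n\ge|T|-1$. A \emph{Gibbs channel} on $(\R^n,\gamma_n)$ is one of the form
\[
m_t(z)=\frac{e^{\beta\ip{v_t}{z}+h_t}}{\sum_se^{\beta\ip{v_s}{z}+h_s}},\qquad\text{where $(v_t)$ realizes $d$ and $h\in\R^T$}.
\]

\begin{theorem}\label{thm:soft}
Let $X$ be a centered Gaussian process on a finite set $T$, and let $\beta>0$. Every channel $m$ with output law $\nu$ on a $CD(1,\infty)$ space satisfies
\begin{equation}\label{eq:soft}
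F_\beta(X;\nu)\le\frac\beta4\,\sD(m)+\frac1\beta\,\delta(m).
\end{equation}
On $(\R^n,\gamma_n)$, equality holds if and only if $m$ is a Gibbs channel. In particular, for $n\ge|T|-1$,
\begin{equation}\label{eq:formula}
F_\beta(X;\nu)=\min\Big\{\frac\beta4\,\sD(m)+\frac1\beta\,\delta(m):\ m\text{ is a channel on $(\R^n,\gamma_n)$ with output law }\nu\Big\}.
\end{equation}
\end{theorem}

\noindent Together with \eqref{eq:reduction}, this determines $\eF_\beta(X;\mu)$ exactly, for each base measure $\mu$. The process enters \eqref{eq:formula} only through $\sD(m)$, which is linear in $d^2$.

\begin{remark}
The right-hand side of \eqref{eq:formula} is a variational problem over functions, and it is less explicit than the integral in \eqref{eq:CR}. In return, no constant is lost. Every coupling bounds $F_\beta$ from below, every channel bounds it from above, and the two families of bounds meet. For $d=0$, \eqref{eq:soft} says only that $\delta(m)\ge0$. Thus the theorem can also be read as a sharp remainder term in the logarithmic Sobolev inequality for partitions of unity.
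\end{remark}

\paragraph{Main results: zero temperature.} Let $\|\cdot\|_*$ denote the nuclear norm of a matrix, that is, the sum of its singular values. If $f:M\to\R^k$ has locally bounded variation, its Jacobian $\nabla f$ is a matrix-valued measure. We write $\int\|\nabla f\|_*\dif\pi$ for the total variation of $e^{-U}\nabla f$ in the nuclear norm. For smooth $f$ this is the usual integral.

\begin{theorem}\label{thm:nuclear}
Let $(M,\pi)$ be a $CD(1,\infty)$ space, and let $f\in L^2(\pi;\R^k)$ have locally bounded variation. For every coupling of $Y\sim\pi$ and $G\sim\gamma_k$,
\begin{equation}\label{eq:nuclear}
\Ex\ip{G}{f(Y)}\le\int\|\nabla f\|_*\dif\pi .
\end{equation}
Equality holds if $(M,\pi)=(\R^k,\gamma_k)$, $Y=G$, and $f$ is the gradient of a convex function.
\end{theorem}

\noindent By the theorem of \citet{Bre}, every law on $\R^k$ with a finite second moment is the image of $\gamma_k$ under the gradient of a convex function. Theorem~\ref{thm:nuclear} says that this map minimizes $\int\|\nabla f\|_*\dif\pi$ among all maps with the same law, defined on any $CD(1,\infty)$ space. For $k=1$ and $f$ an indicator, \eqref{eq:nuclear} is the Gaussian isoperimetric inequality of \citet{ST} and \citet{Bor}, in the generality of \citet{BL}.

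Next, let $\Omega=(\Omega_t)_{t\in T}$ be a partition of $M$ into sets of locally finite perimeter. Let $\sigma_{st}$ be $e^{-U}$ times the surface measure on the intersection of the reduced boundaries of $\Omega_s$ and $\Omega_t$. Its total mass $A_{st}(\Omega)$ is the area of the interface between the two cells. Fixing any order on $T$, we define the perimeter with surface tensions $d$ by
\[
P_d(\Omega)\deq\sum_{s<t}d(s,t)A_{st}(\Omega).
\]
When $d$ separates points, an \emph{argmax partition} of $\R^n$ is one given, up to null sets, by
\[
\Omega_t=\Big\{z:\ \ip{v_t}{z}+h_t=\max_s\big(\ip{v_s}{z}+h_s\big)\Big\},\qquad\text{where $(v_t)$ realizes $d$ and $h\in\R^T$}.
\]
We call $d$ \emph{nondegenerate} if it is realized by affinely independent vectors. This holds whenever the covariance matrix of $X$ is invertible.

\begin{theorem}\label{thm:bubble}
Let $X$ be a centered Gaussian process on a finite set $T$. Every partition $\Omega$ of a $CD(1,\infty)$ space with masses $\pi(\Omega_t)=\nu(t)$ satisfies
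\begin{equation}\label{eq:bubble}
F(X;\nu)\le P_d(\Omega).
\end{equation}
If $d$ separates points and can be realized in $\R^n$, then $(\R^n,\gamma_n)$ has an argmax partition with masses $\nu$, and every such partition attains equality. If $d$ is nondegenerate, then no other partition of any $(\R^n,\gamma_n)$ attains equality.
\end{theorem}

\noindent When $d$ separates points and $n\ge|T|-1$, we obtain an exact counterpart of the majorizing measure theorem:
\[
\Ex\max_{t\in T}X_t=\max_{\nu\in\eP(T)}\ \min_{\Omega:\ \gamma_n(\Omega_t)=\nu(t)}\ \sum_{s<t}d(s,t)A_{st}(\Omega).
\]
For $d(s,t)=\mathbf 1_{\{s\ne t\}}$ and $\pi=\gamma_n$, Theorem~\ref{thm:bubble} is the Gaussian multi-bubble theorem of \citet{MN}; see also \citet{Hei} for related work. Unequal surface tensions model immiscible fluids, a problem that \citet{Law} solved for two bubbles in Euclidean space. To our knowledge, Theorem~\ref{thm:bubble} is new for general tensions, and on general $CD(1,\infty)$ spaces it is new even for equal tensions when $|T|\ge3$.

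\paragraph{Comparison inequalities.} Theorem~\ref{thm:bubble} expresses $F(X;\nu)$ as a minimum of linear functions of the metric. This has the following consequences.

\begin{corollary}\label{cor:comparison}
Let $X,X^1,\dots,X^r$ be centered Gaussian processes on $T$, with canonical metrics $d,d_1,\dots,d_r$.
\begin{enumerate}
\item If $d\ge d_1+\dots+d_r$, then $F(X;\nu)\ge\sum_iF(X^i;\nu)$ for every $\nu$. If, in addition, each $X^i$ is stationary, then
\[
\Ex\max_tX_t\ge\sum_{i=1}^r\Ex\max_tX^i_t .
\]
\item If $d^2\ge\sum_i\lambda_id_i^2$ for a probability vector $(\lambda_i)$, then $F_\beta(X;\nu)\ge\sum_i\lambda_iF_\beta(X^i;\nu)$ for all $\nu$ and $\beta$.
\item Let $X$ be stationary, let $\bar d$ be the average of $d(s,t)$ over $s\ne t$, and let $(G_t)$ be i.i.d.\ standard Gaussians. Then
\[
\Ex\max_tX_t\le\frac{\bar d}{\sqrt2}\,\Ex\max_tG_t .
\]
\end{enumerate}
\end{corollary}

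\noindent For $r=1$, the first statement and \eqref{eq:reduction} give the Sudakov--Fernique inequality. For general $r$, it allows lower bounds from different scales to be added with no loss. The third statement puts the mean distance in the place usually occupied by the diameter, and it is sharp. Concavity properties of the second kind, for cascade fields acting on one spin, underlie the recent work on non-convex spin glasses by \citet{CIM} and \citet{BM}; see also \citet{CHI}.

\paragraph{The method.} We minimize the right-hand side of \eqref{eq:soft} and identify the minimizer through its second variation. The plan is modeled on the stability argument of \citet{MN}. Translations reveal a Gaussian coordinate on which the minimizer does not depend, and that coordinate is then used to build test variations. Translations were used earlier for a single bubble by \citet{MR} and \citet{BBJ}, and summing a second variation over a family of fields goes back to \citet{LS}. The approximation of perimeters by diffuse interface energies is also classical \citep{Mod,Bal}. What is new is that the particular diffuse energy in \eqref{eq:soft} can be minimized exactly at each $\beta$. Its minimizers are smooth, and its stability inequality combines with Bochner's formula into a sum of squares. The singular sets of minimal clusters never have to be considered.

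\paragraph{Organization.} Section~\ref{sec:prelims} collects preliminaries. Theorem~\ref{thm:soft} is proved in Section~\ref{sec:positive}. Section~\ref{sec:zero} contains the proofs of Theorems~\ref{thm:nuclear} and \ref{thm:bubble} and of Corollary~\ref{cor:comparison}. Section~\ref{sec:SK} treats the Sherrington--Kirkpatrick model. Two technical lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelims}

Throughout, $K$ is the covariance matrix of $X$, and $(V_t)_{t\in T}$ are vectors in $\R^{|T|}$ with $\ip{V_s}{V_t}=K_{st}$. For $m\in\eP(T)$ and $\bar V\deq\sum_tm_tV_t$, we have
\begin{equation}\label{eq:variance}
\frac12\sum_{s,t}d^2(s,t)m_sm_t=\sum_tm_t|V_t-\bar V|^2=\sum_tK_{tt}m_t-\ip{m}{Km}.
\end{equation}

\subsection{Optimal couplings}

The following facts are standard. They show, in particular, that $F$ and $F_\beta$ depend on $X$ only through $d$.

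\begin{lemma}\label{lem:coupling}
\begin{enumerate}
\item There is $h\in\R^T$, unique up to an additive constant, such that the random probability vector $m_t\propto e^{\beta X_t+h_t}$ has mean $\nu$. For this $m$,
\begin{equation}\label{eq:gibbs}
F_\beta(X;\nu)=\frac\beta2\,\Ex\sum_{s,t}d^2(s,t)m_sm_t-\frac1\beta\,\Ex D(m\|\nu).
\end{equation}
\item Suppose that $d$ separates points, and let $g(h)\deq\Ex\max_t(X_t+h_t)$. Then
\[
F(X;\nu)=\min_h\{g(h)-\ip{\nu}{h}\}.
\]
For a minimizing $h$, the index $\tau^*=\arg\max_t(X_t+h_t)$ has law $\nu$, and a coupling is optimal if and only if $\tau=\tau^*$ a.s.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $h\mapsto\Ex\log\sum_te^{\beta X_t+h_t}-\ip\nu h$ is invariant under the addition of constants. Modulo constants it is strictly convex, and it is coercive because it is at least $\max_th_t-\ip\nu h$. Its gradient is $\Ex m-\nu$, which gives the existence and uniqueness of $h$. If $\tau\sim\nu$ has conditional law $m'$ given $X$, then
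\[
\beta\,\Ex X_\tau-I(X;\tau)=\Ex\sum_tm'_t(\beta X_t+h_t-\log m'_t)-\ip\nu h+\ip\nu{\log\nu}.
\]
The sum is maximized pointwise by $m'=m$. Gaussian integration by parts gives $\Ex\ip mX=\beta\,\Ex[\sum_tK_{tt}m_t-\ip m{Km}]$, and \eqref{eq:gibbs} follows from \eqref{eq:variance}.

In the second statement, the maximizer of $X+h$ is a.s.\ unique, so $g$ is differentiable and $\nabla g(h)$ is the law of that maximizer. A minimizing $h$ exists by the same coercivity, and it satisfies $\nabla g(h)=\nu$. For any $\tau\sim\nu$ we have $\Ex X_\tau=\Ex[X_\tau+h_\tau]-\ip\nu h\le g(h)-\ip\nu h$, with equality exactly when $\tau=\tau^*$ a.s.
\end{proof}

\subsection{Calculus on $CD(1,\infty)$ spaces}

Let $\dv_\pi W\deq e^U\dv(e^{-U}W)$ and $L\deq\dv_\pi\nabla$. We use three standard facts about a $CD(1,\infty)$ space \citep[Chapters~3--4 and Appendix~C]{BGL}. First, by completeness there are smooth compactly supported \emph{cutoffs} $0\le\chi_j\uparrow1$ with $\|\nabla\chi_j\|_\infty\to0$. Second, Bochner's formula gives, for smooth $x:M\to\R$,
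\begin{equation}\label{eq:bochner}
\tfrac12L|\nabla x|^2-\ip{\nabla x}{\nabla Lx}\ge|\nabla^2x|^2+|\nabla x|^2,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm on tensors. Third, the Poincar\'e inequality $\Var_\pi(x)\le\int|\nabla x|^2\dif\pi$ holds for $x\in W^{1,2}(\pi)$.

\section{The case of positive temperature}\label{sec:positive}

Replacing $X$ by $\beta X$, we take $\beta=1$ in this section. For a channel $m$ with output law $\nu$, put $u_t\deq\sqrt{m_t}$. By \eqref{eq:variance}, the right-hand side of \eqref{eq:soft} equals
\begin{equation}\label{eq:energy}
\eE(m)\deq\int\Big(2|\nabla u|^2-\sum_tm_t\log m_t-\frac12\ip m{Km}\Big)\dif\pi+\sum_t\nu(t)\Big(\frac{K_{tt}}2+\log\nu(t)\Big).
\end{equation}
A \emph{minimizer} on $(M,\pi)$ is a channel that minimizes $\eE$ among all channels on $(M,\pi)$ with output law $\nu$. The next lemma uses only the regularity theory of scalar elliptic equations. It is proved in Appendix~\ref{app}.

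\begin{lemma}\label{lem:regularity}
On every $CD(1,\infty)$ space a minimizer exists. Every minimizer $m$ is smooth and strictly positive. Moreover, there are $\lambda\in\R^T$ and a smooth function $c$ such that $x_t\deq\log m_t$ satisfies
\begin{equation}\label{eq:EL}
Lx_t+\tfrac12|\nabla x_t|^2+x_t+(Km)_t=\lambda_t+c\qquad\text{for all }t\in T.
\end{equation}
\end{lemma}

Given a minimizer, we write $w_t\deq\nabla x_t$ and introduce two Gram matrices, both of which depend on the point of $M$:
\[
\Gamma_{st}\deq\ip{w_s}{w_t},\qquad\tilde K_{st}\deq\ip{V_s-\bar V}{V_t-\bar V}.
\]
For a Gibbs channel these matrices coincide. Our aim is to show that they coincide for a minimizer. For a family of functions $(a_{st})$ on $M$, we use the notation
\[
[a_{st}]\deq\int\sum_{s,t}m_sm_ta_{st}\dif\pi .
\]
Since $\sum_tm_t=1$, we have $\sum_tm_tw_t=0$. Therefore
\begin{equation}\label{eq:cross}
|\nabla\bar V|^2=\sum_{s,t}m_sm_tK_{st}\Gamma_{st}=\sum_{s,t}m_sm_t\tilde K_{st}\Gamma_{st}.
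\end{equation}
This function is at most $\max_t|V_t|^2\cdot\sum_tm_t|w_t|^2$. It is integrable, because $\int\sum_tm_t|w_t|^2\dif\pi=J(m)<\infty$.

\subsection{A Bochner inequality}

\begin{proposition}\label{prop:bochner}
Every minimizer on a $CD(1,\infty)$ space satisfies
\begin{equation}\label{eq:first}
\int\sum_tm_t|\nabla^2x_t|^2\dif\pi=\tfrac12\big[|\nabla^2(x_s-x_t)|^2\big]+[\Gamma_{st}^2]\le[\tilde K_{st}\Gamma_{st}].
\end{equation}
\end{proposition}

\begin{proof}
Let $S\deq\sum_tm_t|\nabla^2x_t|^2$. Differentiating $\sum_tm_tw_t=0$ gives $\sum_tm_t\nabla^2x_t=-\sum_tm_tw_t\otimes w_t$. The squared norm of this tensor is $\sum_{s,t}m_sm_t\Gamma_{st}^2$. The equality in \eqref{eq:first} is thus the decomposition of the second moment $S$ into a variance and a squared mean.

Now take the gradient of \eqref{eq:EL}, pair it with $m_tw_t$, and sum over $t$. The term $\nabla c$ drops out, and by \eqref{eq:cross} we get
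\[
\sum_tm_t\Big(\ip{w_t}{\nabla Lx_t}+\tfrac12\ip{w_t}{\nabla|w_t|^2}+|w_t|^2\Big)+|\nabla\bar V|^2=0 .
\]
Apply \eqref{eq:bochner} to each $x_t$, and use the identity
\begin{equation}\label{eq:div}
m_t\big(L\phi+\ip{w_t}{\nabla\phi}\big)=\dv_\pi(m_t\nabla\phi)
\end{equation}
with $\phi=\frac12|w_t|^2$. The result is
\[
S\le|\nabla\bar V|^2+\dv_\pi W,\qquad W\deq\sum_tm_t(\nabla^2x_t)w_t .
\]
By the Cauchy--Schwarz inequality, $|W|^2\le S\sum_tm_t|w_t|^2$. Integrating against $\chi_j^2$, we find
\[
\int\chi_j^2S\dif\pi\le[\tilde K_{st}\Gamma_{st}]+2\|\nabla\chi_j\|_\infty\Big(J(m)\int\chi_j^2S\dif\pi\Big)^{1/2}.
\]
The left-hand side is therefore bounded in $j$, and letting $j\to\infty$ completes the proof.
\end{proof}

\subsection{A stability inequality}

Fix a minimizer $m$. Let $\eH$ be the space of smooth maps $\psi:M\to\R^T$ such that $\sum_tm_t\psi_t=0$ everywhere and $\int\sum_tm_t(\psi_t^2+|\nabla\psi_t|^2)\dif\pi<\infty$. The last integral defines the squared norm of $\eH$. The quadratic forms
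\[
N(\psi)\deq\int\sum_tm_t\psi_t^2\dif\pi,\qquad
Q(\psi)\deq\int\Big(\sum_tm_t|\nabla\psi_t|^2-\Big|\sum_tm_t\psi_tV_t\Big|^2\Big)\dif\pi
\]
are continuous for this norm.

\begin{lemma}\label{lem:second}
If $\psi\in\eH$ and $\int m_t\psi_t\dif\pi=0$ for all $t$, then $Q(\psi)\ge N(\psi)$.
\end{lemma}

\begin{proof}
Suppose first that $\psi$ has compact support. For small $|\eps|$, the functions $m^\eps_t\deq m_t(1+\eps\psi_t)$ form a channel with output law $\nu$, and
\[
\frac{|\nabla m_t^\eps|^2}{m_t^\eps}=(1+\eps\psi_t)\frac{|\nabla m_t|^2}{m_t}+2\eps\ip{\nabla m_t}{\nabla\psi_t}+\eps^2\,\frac{m_t|\nabla\psi_t|^2}{1+\eps\psi_t}.
\]
At $\eps=0$, the three terms of the integrand in \eqref{eq:energy} have second derivatives $\sum_tm_t|\nabla\psi_t|^2$, $-\sum_tm_t\psi_t^2$, and $-|\sum_tm_t\psi_tV_t|^2$. Minimality gives $Q(\psi)-N(\psi)\ge0$.

In general, fix a smooth compactly supported $\varrho$ with $\int\varrho\dif\pi=1$, and let $a_{j,t}\deq\int\chi_jm_t\psi_t\dif\pi$. Then $\sum_ta_{j,t}=0$ and $a_{j,t}\to0$. The maps $(\chi_j\psi_t-a_{j,t}\varrho/m_t)_t$ have compact support, satisfy the hypotheses, and converge to $\psi$ in $\eH$.
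\end{proof}

The inequality complementary to \eqref{eq:first} requires some spare Gaussian coordinates.

\begin{proposition}\label{prop:stability}
Let $(M,\pi)$ be the product of a $CD(1,\infty)$ space with $(\R^{|T|},\gamma_{|T|})$. Every minimizer on $(M,\pi)$ satisfies
\begin{equation}\label{eq:second}
[\tilde K_{st}^2]\le[\tilde K_{st}\Gamma_{st}].
\end{equation}
\end{proposition}

\begin{proof}
For $e\in\R^{|T|}$, let $\partial_e$ be the derivative in direction $e$ along the Gaussian factor. The linear map $e\mapsto(\int\partial_em_t\dif\pi)_{t\in T}$ takes values in the space of vectors with zero sum, which has dimension $|T|-1$. Choose a unit vector $e$ in its kernel.

We first show that $\partial_em=0$. Let $\psi_t\deq\partial_ex_t$. Since $|\nabla\psi_t|\le|\nabla^2x_t|$, Proposition~\ref{prop:bochner} gives $\psi\in\eH$, and $\int m_t\psi_t\dif\pi=0$ by the choice of $e$. Apply $\partial_e$ to \eqref{eq:EL} and use $\partial_eL=L\partial_e-\partial_e$ to get
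\[
L\psi_t+\ip{w_t}{\nabla\psi_t}+\sum_sK_{ts}m_s\psi_s=\partial_ec .
\]
Multiply by $\chi_jm_t\psi_t$ and sum over $t$, so that the right-hand side vanishes. Integrating by parts with \eqref{eq:div} and letting $j\to\infty$, we obtain $Q(\psi)=0$. Lemma~\ref{lem:second} now forces $N(\psi)=0$, as claimed.

Let $\zeta$ be the coordinate in direction $e$. It is a standard Gaussian variable, independent of $m$ and $\nabla m$. For each coordinate $i$ of the vectors $V_t$, define
\[
\psi^i_t\deq\zeta\,(V_t^i-\bar V^i).
\]
Then $\psi^i\in\eH$ and $\int m_t\psi_t^i\dif\pi=0$. The gradient $\nabla\psi^i_t=(V_t^i-\bar V^i)e-\zeta\nabla\bar V^i$ is a sum of two orthogonal vectors, and the first of them contributes exactly $N(\psi^i)$ to $Q(\psi^i)$. Hence Lemma~\ref{lem:second} gives
\[
0\le Q(\psi^i)-N(\psi^i)=\int\Big(|\nabla\bar V^i|^2-\Big|\sum_tm_t(V_t^i-\bar V^i)(V_t-\bar V)\Big|^2\Big)\dif\pi .
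\]
Sum over $i$. The first terms add up to $[\tilde K_{st}\Gamma_{st}]$ by \eqref{eq:cross}, and the second terms add up to $[\tilde K_{st}^2]$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:soft}}

A channel on a $CD(1,\infty)$ space $M_0$ is also a channel on the product $M=M_0\times\R^{|T|}$, with the same output law and the same value of $\eE$. To prove \eqref{eq:soft}, it therefore suffices to show that a minimizer $m$ on $M$ has $\eE(m)=F_1(X;\nu)$.

Adding \eqref{eq:first} and \eqref{eq:second}, we obtain
\[
\tfrac12\big[|\nabla^2(x_s-x_t)|^2\big]+\big[(\Gamma_{st}-\tilde K_{st})^2\big]\le0 .
\]
Since $m$ is smooth and positive, it follows that
\begin{equation}\label{eq:rigid}
\nabla^2(x_s-x_t)=0\quad\text{and}\quad\Gamma_{st}=\tilde K_{st}\qquad\text{everywhere, for all }s,t .
\end{equation}
In particular, $\frac12|w_t|^2+(Km)_t=\frac12K_{tt}+\frac12|\bar V|^2$. Fix $o\in T$, and put
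\[
h_t\deq\lambda_t-\tfrac12K_{tt},\qquad Z_t\deq(x_t-h_t)-(x_o-h_o).
\]
Then \eqref{eq:EL} and \eqref{eq:rigid} give
\[
LZ_t=-Z_t,\qquad\ip{\nabla Z_s}{\nabla Z_t}=\ip{V_s-V_o}{V_t-V_o}.
\]
Consider a linear combination $Z=\sum_ta_tZ_t$. It satisfies $LZ=-Z$ and $|\nabla Z|^2=\sigma^2$, where $\sigma^2$ is the variance of $\sum_ta_t(X_t-X_o)$. For $\phi\in C_c^\infty(\R)$, integrating $LZ=-Z$ against $\chi_j\phi(Z)$ and letting $j\to\infty$ gives
\[
\int Z\phi(Z)\dif\pi=\sigma^2\int\phi'(Z)\dif\pi .
\]
This identity characterizes the law $N(0,\sigma^2)$. Thus $(Z_t)$ has the same law as $(X_t-X_o)$.

Now $m_t\propto e^{Z_t+h_t}$ and $m$ has mean $\nu$, so $m$ has the law of the random vector in Lemma~\ref{lem:coupling}. Also, $J(m)=\int\sum_tm_t\tilde K_{tt}\dif\pi=\frac12\sD(m)$ by \eqref{eq:rigid} and \eqref{eq:variance}. By \eqref{eq:gibbs},
\begin{equation}\label{eq:value}
\eE(m)=\tfrac14\sD(m)+\tfrac12J(m)-I(m)=\tfrac12\sD(m)-I(m)=F_1(X;\nu).
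\end{equation}
This proves \eqref{eq:soft}.

If a channel on $(\R^n,\gamma_n)$ attains equality, then it is a minimizer on $\R^n\times\R^{|T|}$. By \eqref{eq:rigid}, each $x_t-x_o$ is an affine function on $\R^n$, and the gradients of these functions realize $d$. So the channel is a Gibbs channel. Conversely, a Gibbs channel with output law $\nu$ has $J(m)=\frac12\sD(m)$, and \eqref{eq:value} applies to it. For $n\ge|T|-1$ such a channel exists by Lemma~\ref{lem:coupling}, which gives \eqref{eq:formula}. \qed

\section{The case of zero temperature}\label{sec:zero}

\subsection{The proof of Theorem~\ref{thm:nuclear}}

By the following approximation lemma, proved in Appendix~\ref{app}, it suffices to establish \eqref{eq:nuclear} for smooth compactly supported $f$.

\begin{lemma}\label{lem:approx}
If $f\in L^2(\pi;\R^k)$ has locally bounded variation, then there are $f_j\in C_c^\infty(M;\R^k)$ with $f_j\to f$ in $L^2(\pi)$ and $\limsup_j\int\|\nabla f_j\|_*\dif\pi\le\int\|\nabla f\|_*\dif\pi$.
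\end{lemma}

We turn $f$ into a channel by adding a small noise, whose shape is chosen to balance distortion against Fisher information. Fix $\eps>0$ and define the $k\times k$ matrix field
\[
\Sigma\deq\big(\nabla f\,\nabla f^{\top}+\eps^2\mathrm{Id}\big)^{1/2},\qquad
B\deq\int\tr\Sigma\dif\pi\le\int\|\nabla f\|_*\dif\pi+k\eps .
\]
The field $\Sigma$ is smooth and positive definite, and it is constant outside a compact set. Below, $\beta\ge2$, and $C$ denotes constants that do not depend on $\beta$.

Let $G'\sim\gamma_k$ be independent of $(G,Y)$, and set
\[
\xi\deq f(Y)+\beta^{-1/2}\Sigma(Y)^{1/2}G' .
\]
Let $\tau$ be the point nearest to $\xi$ in the finite grid $T_\beta\deq(\beta^{-1}\mathbb Z\cap[-\beta,\beta])^k$. Since $f$ and $\Sigma$ are bounded,
\[
\Ex|\tau-\xi|^2\le C\beta^{-2},\qquad\log|T_\beta|\le C\log\beta .
\]
We apply Theorem~\ref{thm:soft} to the process $X_t=\ip Gt$ on $T_\beta$, whose canonical metric is Euclidean, and to the channel $m_t(y)=\mathbf P[\tau=t\mid Y=y]$. Its output law $\nu$ is the law of $\tau$.

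Two conditionally independent copies of $\xi$ given $Y$ have mean squared distance $2B/\beta$. Hence
\[
\sD(m)\le\big(\sqrt{2B/\beta}+C/\beta\big)^2 .
\]
Let $p_y$ be the density of $N(f(y),\Sigma(y)/\beta)$. Each $m_t(y)$ is the integral of $p_y$ over one cell of the grid. The Cauchy--Schwarz inequality on each cell, followed by the formula for the Fisher information of a Gaussian family, gives
\[
\sum_t\frac{|\nabla m_t|^2}{m_t}\le\int_{\R^k}\frac{|\nabla_yp_y|^2}{p_y}
=\beta\tr\big(\Sigma^{-1}\nabla f\,\nabla f^\top\big)+\frac12\big|\Sigma^{-1/2}(\nabla\Sigma)\Sigma^{-1/2}\big|^2\le\beta\tr\Sigma+C .
\]
So $J(m)\le\beta B+C$. Since $\delta(m)\le\frac12J(m)$, \eqref{eq:soft} yields
\[
F_\beta(X;\nu)\le B+C\beta^{-1/2}.
\]
On the other hand, $(X,\tau)$ is a coupling with $I(X;\tau)\le\log|T_\beta|$, and so
\[
F_\beta(X;\nu)\ge\Ex\ip G\tau-\frac{\log|T_\beta|}\beta\ge\Ex\ip G{f(Y)}-C\beta^{-1/2}.
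\]
Letting $\beta\to\infty$ and then $\eps\downarrow0$ proves \eqref{eq:nuclear}.

Finally, let $f$ be the gradient of a convex function on $\R^k$. Then $\nabla f$ is a positive semidefinite matrix measure, so $\|\nabla f\|_*=\dv f$. Gaussian integration by parts against $\chi_j$ gives $\int\dv f\dif\gamma_k=\Ex\ip G{f(G)}$ in the limit. \qed

\subsection{The proof of Theorem~\ref{thm:bubble}}

Let $\mathsf n_{st}$ be the unit normal to the interface between $\Omega_s$ and $\Omega_t$ that points into $\Omega_s$. The structure theorem for partitions of locally finite perimeter \citep[Section~4.4]{AFP} states that, for any vectors $(b_t)$, the map $f=\sum_tb_t\mathbf 1_{\Omega_t}$ satisfies
\begin{equation}\label{eq:jump}
e^{-U}\nabla f=\sum_{s<t}(b_s-b_t)\otimes\mathsf n_{st}\ \sigma_{st},
\end{equation}
and that the measures $\sigma_{st}$ are mutually singular. On $(\R^n,\gamma_n)$, if $b_t\in\R^n$ and all $A_{st}(\Omega)$ are finite, integration by parts then gives
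\begin{equation}\label{eq:IBP}
\sum_t\int_{\Omega_t}\ip{b_t}{z}\dif\gamma_n(z)=\sum_{s<t}\int\ip{b_s-b_t}{\mathsf n_{st}}\dif\sigma_{st}.
\end{equation}

\paragraph{The inequality and its sharpness.} Take $f=\sum_tV_t\mathbf 1_{\Omega_t}$. By \eqref{eq:jump}, $\int\|\nabla f\|_*\dif\pi=P_d(\Omega)$. Given a coupling $(X,\tau)$ with $\tau\sim\nu$, enlarge the probability space so that $X_t=\ip{V_t}G$ for a standard Gaussian vector $G$, and draw $Y$ from $\pi(\,\cdot\mid\Omega_\tau)$. Then $Y\sim\pi$ and $X_\tau=\ip G{f(Y)}$. Thus \eqref{eq:bubble} follows from \eqref{eq:nuclear}.

Suppose that $d$ separates points and is realized by $(v_t)$ in $\R^n$. Lemma~\ref{lem:coupling} provides an argmax partition with masses $\nu$. For any such partition, $\mathsf n_{st}=(v_s-v_t)/d(s,t)$. So \eqref{eq:IBP} with $b_t=v_t$ exhibits a coupling whose value is $P_d(\Omega)$, and equality holds in \eqref{eq:bubble}.

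\paragraph{Uniqueness.} Let $d$ be nondegenerate. Let $\Omega$ be a partition of $(\R^n,\gamma_n)$ with masses $\nu$ such that $P\deq P_d(\Omega)=F(X;\nu)$. Let $\Omega^*$ be the argmax partition with masses $\nu$ for the vectors $(V_t)$. Write $A_{st}$ and $A^*_{st}$ for the interface areas of $\Omega$ and $\Omega^*$. By affine independence, the map $z\mapsto(\ip{V_t}z)_t$ is onto $\R^T$ modulo constants, so $A^*_{st}>0$ for all $s\ne t$.

\emph{Step 1: the interface areas agree.} Let $(V'_t)$ be any vectors in $\R^{|T|}$, and let $X'_t=\ip{V'_t}G$. Apply \eqref{eq:bubble} to $X'$ and $\Omega$, and apply \eqref{eq:IBP} to $\Omega^*$. This gives
\[
\sum_{s<t}A_{st}|V'_s-V'_t|\ \ge\ F(X';\nu)\ \ge\ \sum_{s<t}A^*_{st}\frac{\ip{V'_s-V'_t}{V_s-V_t}}{d(s,t)},
\]
with equality at $V'=V$. The two outer expressions therefore have the same derivative at $V$. That is, $\sum_{s<t}(A_{st}-A^*_{st})\dot d_{st}=0$ for every first-order variation $(\dot d_{st})$ of the edge lengths. The edge lengths of a nondegenerate simplex can be varied independently, so $A_{st}=A_{st}^*$.

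\emph{Step 2: the Hessian of $F$ in the masses.} The function $g$ of Lemma~\ref{lem:coupling} is smooth, since the increments of $X$ are nondegenerate. Raising $h_t$ moves the interface between $\Omega^*_s$ and $\Omega^*_t$ at normal speed $1/d(s,t)$. By Step~1, the Hessian $\Lambda$ of $g$ at the optimal $h$ is thus given by
\begin{equation}\label{eq:laplacian}
\ip{\theta}{\Lambda\theta}=\sum_{s<t}\frac{A_{st}}{d(s,t)}(\theta_s-\theta_t)^2 .
\end{equation}
It is positive definite on vectors with zero sum, and we write $\Lambda^{-1}$ for its inverse on that space. By Legendre duality, $F(X;\cdot)$ is smooth near $\nu$, with Hessian $-\Lambda^{-1}$ at $\nu$.

\emph{Step 3: random shifts.} For $\rho\in(0,1)$ and $y\in\R^n$, consider the partition
\[
\Omega^y_t\deq\big\{z:\ \sqrt{1-\rho^2}\,z+\rho y\in\Omega_t\big\},\qquad\nu^y(t)\deq\gamma_n(\Omega_t^y).
\]
A change of variables on each interface and Gaussian convolution give
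\[
\int P_d(\Omega^y)\dif\gamma_n(y)=\sqrt{1-\rho^2}\,P,\qquad\int\nu^y\dif\gamma_n(y)=\nu .
\]
Let $a_t\deq\int_{\Omega_t}z\dif\gamma_n(z)$, and note that $\sum_ta_t=0$. By the Hermite expansion of $\mathbf 1_{\Omega_t}$, we have $(\nu^y(t)-\nu(t))/\rho\to\ip{a_t}y$ in $L^2(\gamma_n)$ as $\rho\downarrow0$. Define vectors $b_t\in\R^n$ by $b=\Lambda^{-1}a$, one coordinate at a time, and put $B\deq\sum_t\ip{a_t}{b_t}$. The function $F(X;\cdot)$ is bounded on $\eP(T)$. So \eqref{eq:bubble} for $\Omega^y$ and Taylor's formula give
\[
\sqrt{1-\rho^2}\,P\ \ge\ \int F(X;\nu^y)\dif\gamma_n(y)=P-\frac{\rho^2}2B+o(\rho^2).
\]
It follows that $B\ge P$.

\emph{Step 4: conclusion.} By \eqref{eq:IBP} and \eqref{eq:laplacian}, respectively,
\[
B=\sum_{s<t}\int\ip{b_s-b_t}{\mathsf n_{st}}\dif\sigma_{st},\qquad B=\sum_{s<t}\frac{A_{st}}{d(s,t)}|b_s-b_t|^2 .
\]
Therefore
\[
\sum_{s<t}d(s,t)\int\Big|\mathsf n_{st}-\frac{b_s-b_t}{d(s,t)}\Big|^2\dif\sigma_{st}=P-2B+B\le0 .
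\]
Hence $B=P$. Since every $A_{st}$ is positive and $\mathsf n_{st}$ is a unit vector, the vectors $(b_t)$ realize $d$. The identity $\sum_t\int_{\Omega_t}\ip{b_t}z\dif\gamma_n=B=F(X;\nu)$ now says that $\Omega$ defines an optimal coupling for the process $(\ip{b_t}z)_{t\in T}$. By Lemma~\ref{lem:coupling}, $\Omega$ is an argmax partition. \qed

\subsection{The proof of Corollary~\ref{cor:comparison}}

For the first statement we may assume that $d$ separates points. Otherwise, add independent $N(0,\eps^2)$ variables to the $X_t$, which increases $d$, and let $\eps\downarrow0$ at the end. Let $\Omega$ be an argmax partition for $X$ with masses $\nu$. By Theorem~\ref{thm:bubble},
\[
F(X;\nu)=P_d(\Omega)\ge\sum_iP_{d_i}(\Omega)\ge\sum_iF(X^i;\nu).
\]
The claim about maxima follows from the case $\nu=\su_T$, by \eqref{eq:reduction} and \eqref{eq:stationary}. The second statement follows in the same way from Theorem~\ref{thm:soft}, with a Gibbs channel for $X$ in place of $\Omega$.

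For the third statement, let $\Omega$ be the argmax partition for $(G_t)$ with $h=0$. Its masses are equal, its interface areas are equal, and $\sqrt2\sum_{s<t}A_{st}(\Omega)=\Ex\max_tG_t$. Hence
\[
\Ex\max_tX_t=F(X;\su_T)\le P_d(\Omega)=\frac{\bar d}{\sqrt2}\,\Ex\max_tG_t ,
\]
as claimed. \qed

\section{Example: The Sherrington--Kirkpatrick model}\label{sec:SK}

Let $T=\{-1,1\}^N$, and let $R(s,t)\deq\frac1N\sum_is_it_i$ be the overlap. The mixed $p$-spin Hamiltonian $X^\xi$ has covariance $N\xi(R(s,t))$, where $\xi(r)=\sum_{p\ge1}c_p^2r^p$ and $\xi(1)<\infty$. The Sherrington--Kirkpatrick model is the case $\xi(r)=r^2$. For that model, \citet{CR} showed that the Parisi formula gives the free energy up to universal factors at each $N\ge2$. Theorem~\ref{thm:soft} gives an exact minimum principle over overlap distributions at each $N$.

Consider channels on $(\R^n,\gamma_n)$, with $n=2^N$ and output law $\su_T$. The \emph{overlap law} of such a channel is the law of $R(\tau,\tau')$, where $\tau,\tau'$ are two conditionally independent outputs. Let $\mathscr D_N$ be the set of all overlap laws, and for $\alpha\in\mathscr D_N$ define
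\[
\mathsf S_N(\alpha)\deq\frac1N\min\{\delta(m):\ m\text{ has overlap law }\alpha\}.
\]
The minimum is attained, by the compactness argument in the proof of Lemma~\ref{lem:regularity}. The functional $\mathsf S_N$ depends on neither $\beta$ nor $\xi$.

\begin{corollary}
For all $N$, $\beta$, and $\xi$,
\[
\frac\beta N\,\eF_\beta(X^\xi;\su_T)=\min_{\alpha\in\mathscr D_N}\Big\{\mathsf S_N(\alpha)+\frac{\beta^2}2\int\big(\xi(1)-\xi(r)\big)\,\alpha(\mathrm dr)\Big\}.
\]
The unique minimizer is the law of the overlap of two independent samples from the Gibbs measure, averaged over the disorder.
\end{corollary}

\begin{proof}
The process $X^\xi$ is stationary, and $d^2(s,t)=2N(\xi(1)-\xi(R(s,t)))$. The formula follows from \eqref{eq:stationary} and \eqref{eq:formula}. If $\alpha$ is a minimizer, then a channel attaining $\mathsf S_N(\alpha)$ attains equality in \eqref{eq:soft}, so it is a Gibbs channel. Its output law is uniform, so $h$ is constant by Lemma~\ref{lem:coupling}. The channel therefore has the law of the random Gibbs measure.
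\end{proof}

We do not have a closed form for $\mathsf S_N$. In the limit $N\to\infty$, a Legendre structure in the variable $\beta^2$ was derived from the Parisi formula by \citet{AC}. At zero temperature, Corollary~\ref{cor:comparison} applies: if $\sqrt{\xi(1)-\xi}\ge\sum_i\sqrt{\xi_i(1)-\xi_i}$ on $[-1,1]$, then $\Ex\max_tX^\xi_t\ge\sum_i\Ex\max_tX_t^{\xi_i}$ for every $N$.

\appendix

\section{Omitted proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:regularity}]
\emph{Existence.} The constant channel $m=\nu$ is admissible, and the terms of \eqref{eq:energy} other than $|\nabla u|^2$ are bounded. Along a minimizing sequence, $u$ is therefore bounded in $W^{1,2}(\pi)$. By Rellich's theorem on compact sets, a subsequence converges weakly and almost everywhere. The constraints and the bounded terms pass to the limit by dominated convergence, and $\int|\nabla u|^2\dif\pi$ is weakly lower semicontinuous. So the limit is a minimizer.

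\emph{The weak equation.} Let $m$ be any minimizer. For a bounded $\phi\in W^{1,2}(\pi;\R^T)$ and small $|\eps|$, the squared coordinates of $(u+\eps\phi)/|u+\eps\phi|$ form a channel. Signs of the coordinates do not affect \eqref{eq:energy}, and $a\mapsto a^2\log a^2$ is $C^1$. So $\eE$ and the output law are $C^1$ along finite-dimensional families of such variations, whose velocity at $\eps=0$ is $\phi-\ip u\phi u$.

The constraint on the output law is nondegenerate. Indeed, suppose that $\theta\in\R^T$ annihilates all its first variations. Then $(\theta_t-\ip\theta m)u_t=0$ a.e.\ for all $t$. The Sobolev function $\ip\theta m$ thus takes finitely many values, so it is constant on the connected manifold $M$. Since every $\nu(t)$ is positive, $\theta$ is a constant vector.

The Lagrange multiplier rule now gives $\lambda\in\R^T$ such that
\begin{equation}\label{eq:weak}
\int\ip{\nabla u_t}{\nabla\phi}\dif\pi=\int\big(|\nabla u|^2u_t-b_t\big)\phi\dif\pi
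\end{equation}
for all $t$ and all bounded scalar $\phi\in W^{1,2}(\pi)$, where
\[
b_t\deq\tfrac12\big(p_t-\ip mp\big)u_t,\qquad p_t\deq\lambda_t-\log m_t-(Km)_t .
\]
With the convention $0\log0=0$, each $b_t$ is a bounded H\"older continuous function of $u$.

\emph{Regularity.} Let $\omega\deq\sum_tu_t$, so that $1\le\omega\le\sqrt{|T|}$, and let $r_t\deq u_t/\omega$. Test \eqref{eq:weak} with $\omega\phi$, test the sum over $t$ of the equations \eqref{eq:weak} with $u_t\phi$, and subtract. The terms with $|\nabla u|^2$ cancel, and we obtain, in the weak sense,
\[
\dv_\pi(\omega^2\nabla r_t)=\omega b_t-u_t\sum_sb_s .
\]
In each chart this is a scalar uniformly elliptic equation with a bounded right-hand side. By the De Giorgi--Nash theorem \citep[Theorem~8.24]{GT}, $r$ is locally H\"older continuous. So are $\omega=1/|r|$ and $u=r/|r|$. The Schauder theory for equations in divergence form \citep[Section~8.11]{GT} then gives $r\in C^{1,\alpha}_{\rm loc}$ for some $\alpha>0$. The coefficients are now in $C^{1,\alpha}_{\rm loc}$ and the right-hand side is H\"older continuous, so the classical Schauder theory gives $r,u\in C^2$. In particular,
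\begin{equation}\label{eq:strong}
Lu_t=b_t-|\nabla u|^2u_t
\end{equation}
holds pointwise.

\emph{Positivity.} We have $b_t\le u_t(C-\log u_t)$ for some $C\ge2$, and $a\mapsto a(C-\log a)$ is increasing on $[0,2]$. Fix $t$, and let $y\deq-\log(u_t+\eps)$ for $\eps\in(0,1)$. Then $b_t/(u_t+\eps)\le C+y$. From \eqref{eq:strong}, and from \eqref{eq:weak} with $\phi=1/(u_t+\eps)$, we get
\[
Ly+y\ge-C,\qquad\int|\nabla y|^2\dif\pi\le C+\bar y,\quad\text{where }\bar y\deq\int y\dif\pi\ge-\log2 .
\]
Since $\nu(t)>0$, there is $\kappa>0$ with $\pi(u_t\ge\kappa)\ge\kappa$. By the Poincar\'e inequality,
\[
\kappa\,\big(\bar y-\log(1/\kappa)\big)_+^2\le\Var_\pi(y)\le C+\bar y .
\]
Hence $\bar y$ and $\|y\|_{L^2(\pi)}$ are bounded uniformly in $\eps$. The local maximum estimate for subsolutions \citep[Theorem~8.17]{GT} then bounds $y$ from above on each compact set, uniformly in $\eps$. So $u_t>0$ everywhere.

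Each $b_t$ is a smooth function of $u$ on the open positive orthant, so bootstrapping \eqref{eq:strong} shows that $u$ is smooth. Finally, $2Lu_t/u_t=Lx_t+\frac12|\nabla x_t|^2$, and \eqref{eq:strong} becomes \eqref{eq:EL} with $c=-\ip mp-2|\nabla u|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Fix a cutoff $\chi=\chi_j$ and $\eps>0$. Write $\chi=\sum_i\theta_i$ as a finite sum of nonnegative smooth functions, each compactly supported in a chart. Choose the charts so small that, in each of them, the metric is within a factor $1+\eps$ of the Euclidean one and the density of $\pi$ is within a factor $1+\eps$ of a constant. Let $f_\eta\deq\sum_i(\theta_if)*\varrho_\eta$, where $\varrho_\eta$ is a mollifier and each convolution is taken in its own chart. Then $f_\eta$ is smooth and compactly supported, and $f_\eta\to\chi f$ in $L^2(\pi)$ as $\eta\downarrow0$. Its differential is
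\[
\mathrm df_\eta=\sum_i(\theta_i\,\mathrm df)*\varrho_\eta+\sum_i(f\otimes\mathrm d\theta_i)*\varrho_\eta .
\]
The second sum converges in $L^1(\pi)$ to $f\otimes\mathrm d\chi$. For the first sum, note that Euclidean convolution does not increase the total variation of a measure in any norm. Hence, with $C$ depending only on the dimension of $M$,
\[
\limsup_{\eta\downarrow0}\int\|\nabla f_\eta\|_*\dif\pi\le(1+\eps)^C\int\|\nabla f\|_*\dif\pi+\|\nabla\chi_j\|_\infty\int|f|\dif\pi .
\]
Let $\eps\downarrow0$ and $j\to\infty$, and take a diagonal sequence.
\end{proof}

\end{document}
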